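# Column Generation and Kelley's Method in Fixed Dimension

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that classical column generation, with no stabilization, makes a strongly polynomial number of iterations when the number of linking constraints is fixed. For $d$ constraints imposed on a $0/1$ polytope in $\mathbf R^m$, the bound is $O_d((m\log m)^{d+1})$ for arbitrary real data. Polynomial bounds were previously known for $d=1$ (Mehlhorn and Ziegelmann 2000, Jüttner 2005). The same analysis shows that Kelley's cutting plane method minimizes a Lipschitz convex function of $d$ variables to accuracy $\epsilon$ in $O_d(\log^{d+1}(1/\epsilon))$ iterations, where the standard bound is $O_d(\epsilon^{-d})$. We require only that all cuts be kept and that ties in the master problem be broken consistently, for example lexicographically. For every $d\ge2$, instances without ties show that the second bound is the exact worst-case order and that the first is sharp up to logarithmic factors.

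## 1 Introduction

In this paper, we bound the number of iterations of two of the oldest methods in large-scale optimization. The first is column generation (Dantzig and Wolfe 1960), applied to
$$
\min\{c^Tx : Ax\ge b,\ x\in\operatorname{conv}\mathcal X\}, \tag{1}
$$
where $\mathcal X\subseteq\{0,1\}^m$ and $A$ has $d$ rows. The set $\mathcal X$ may consist of the paths, spanning trees or matchings of a graph, and it is accessed only through linear optimization. The method solves (1) over the points of $\mathcal X$ found so far, adds a point of most negative reduced cost, and repeats.

The second is the cutting plane method of Cheney and Goldstein (1959) and Kelley (1960) for
$$
\min\{f(\pi):\pi\in\Pi\}, \tag{2}
$$
where $f$ is convex and $\Pi\subset\mathbf R^d$ is compact and convex. It minimizes the maximum of the tangent planes found so far and adds a tangent plane at the minimizer. Column generation is Kelley's method applied to the Lagrangian dual of (1).

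The case $d=1$ is well understood. Handler and Zang (1980) used the method for shortest paths with a resource constraint. Mehlhorn and Ziegelmann (2000) formulated it for any number of resources under the name *hull approach*. For one resource and integer data, they proved that the number of iterations is logarithmic in the magnitude of the data. Jüttner (2005) gave the strongly polynomial bound $O(m\log^3m)$, again for one constraint. Strongly polynomial bounds for the related one-dimensional Newton method are due to Radzik (1998), Goemans et al. (2017) and Dadush et al. (2020).

To our knowledge, it has remained open whether the method is polynomial for any $d\ge2$, even in the weak sense. Problem (1) can be solved efficiently for fixed $d$ by other means, such as multidimensional parametric search (Norton et al. 1992). For Kelley's method, however, the standard guarantee comes from a packing argument and has order $\epsilon^{-d}$. Examples of Nemirovski (see Hiriart-Urruty and Lemaréchal 1993, Chapter XV) suggest that a power of $1/\epsilon$ is unavoidable.

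Our main contribution is to show that, in fixed dimension, a power of $1/\epsilon$ can arise only from an inconsistent choice among tied solutions of the master problem. If there are no ties, or if they are resolved by a fixed rule such as the lexicographic or least-norm rule, then the bounds in Table 1 hold.

| Setting | Upper bound | Lower bound, $d\ge2$ |
|---|---|---|
| Problem (1), arbitrary real data | $O_d((m\log m)^{d+1})$ | $\Omega_d(m^{d+1})$ |
| Problem (1), $Ax$ and $c^Tx$ integral and bounded by $U$ on $\mathcal X$ | $O_d(\log^{d+1}U)$ | $\Omega_d(\log^{d+1}U)$ |
| Problem (2), relative accuracy $\epsilon$ | $O_d(\log^{d+1}(1/\epsilon))$ | $\Omega_d(\log^{d+1}(1/\epsilon))$ |

*Table 1: Worst-case numbers of iterations proved in this paper ($m,U\ge2$ and $\epsilon\le1/2$).*

Section 2 writes both methods as one algorithm, states the upper bounds, and discusses ties. Section 3 gives the lower bounds. The longer proofs are in the Appendix. We begin with some notation.

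### 1.1 Definitions

Logarithms are to base 2 and $\|\cdot\|$ is the Euclidean norm. Constants in $O_d$ and $\Omega_d$ depend only on $d$. A *cut* is an affine function $g$ on $\mathbf R^D$. It is *satisfied* at $y$ if $g(y)\le0$, and otherwise $g(y)$ is its *violation*. Its *coefficient vector* is the $a\in\mathbf R^{D+1}$ with $g(y)=a^T(y,1)$.

Let $y_k$ minimize a convex function $\varphi_0$ over a set $Y_k$, for $k=1,2,\ldots$. These choices are *consistent* if there are convex functions $\varphi_1,\ldots,\varphi_q$, independent of $k$, such that each $y_k$ is the unique lexicographic minimizer of $\Phi=(\varphi_0,\ldots,\varphi_q)$ over $Y_k$. Unique minimizers are consistent, with $q=0$. So are lexicographically smallest minimizers and minimizers of least norm.

## 2 Cutting Planes with a Fixed Number of Variables

Section 2.1 recalls the argument for one constraint. Section 2.2 states the general algorithm, Section 2.3 bounds its number of iterations, and Section 2.4 compares the result with the classical slow examples.

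### 2.1 The hull approach with one constraint

For $d=1$, map each $x\in\mathcal X$ to the point $(Ax,c^Tx)$ of the plane. The current solution lies on a chord between two points of the lower convex hull. This chord and supporting lines at its ends enclose a triangle that contains all points found later. The next point is the one farthest below the chord, and the next triangle has at most a quarter of the area. This is the argument of Mehlhorn and Ziegelmann (2000).

Section 3 shows that no such geometric rate is available for $d\ge2$. The method can instead behave like a counter with $d+1$ digits, in which progress on one digit resets all the later ones. Our upper bound shows that nothing worse can happen.

### 2.2 The cutting plane algorithm

Let $Y\subseteq\mathbf R^D$ be convex, and let $\mathcal G$ be a family of cuts that are all satisfied at some common point of $\mathbf R^D$.

**Algorithm 1** (Most violated cut)

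1. Set $Y_1=Y$ and $k=1$.
2. Let $y_k$ be a consistently chosen minimizer of $\varphi_0$ over $Y_k$.
3. Let $g_k\in\mathcal G$ maximize $g(y_k)$, and put $V_k=g_k(y_k)$.
4. If $V_k\le0$, stop. Otherwise set $Y_{k+1}=\{y\in Y_k:g_k(y)\le0\}$, increase $k$, and return to Step 2.

Ties in Step 3 may be broken arbitrarily. Both methods of the introduction are instances with $D=d+1$.

*Column generation.* Start from any $\mathcal X_0\subseteq\mathcal X$ over which (1) is feasible. The dual variables are $y=(\pi,\mu)$, and
$$
\varphi_0(y)=-\pi^Tb-\mu,\qquad g_x(y)=\pi^TAx+\mu-c^Tx\quad(x\in\mathcal X).
$$
The set $Y$ is given by $\pi\ge0$ and $g_x\le0$ for $x\in\mathcal X_0$. Step 2 solves the dual of the restricted master problem, and Step 3 is pricing. Minimizing $\pi_1,\ldots,\pi_d$ in turn over the optimal face is a consistent rule. A first phase with artificial columns has the same form, with $c=0$ and a different $Y$.

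*Kelley's method.* Let $\ell_j(\pi)=f(\pi^j)+s_j^T(\pi-\pi^j)$, where $s_j$ is a subgradient at the iterate $\pi^j$, and let $\pi^0\in\Pi$ be arbitrary. Here $y=(\pi,\theta)$, $\varphi_0(y)=\theta$, and $Y=\{y:\pi\in\Pi,\ \theta\ge\ell_0(\pi)\}$. The cuts are $\ell(\pi)-\theta$, where $\ell$ ranges over the tangent planes of $f$. Thus $V_k=f(\pi^k)-\theta_k$, which is an upper bound on $f(\pi^k)-\min_\Pi f$.

### 2.3 Properties of the cutting plane algorithm

Consider the first $N$ iterations of a run, and assume $V_1,\ldots,V_N>0$. Let $a_j$ be the coefficient vector of $g_j$, and define
$$
z_k=\frac{(y_k,1)}{V_k},\qquad M_{kj}=z_k^Ta_j=\frac{g_j(y_k)}{V_k}.
$$
Steps 3 and 4 give
$$
M_{kk}=1,\qquad M_{kj}\le1\ \text{ for all }j,\qquad M_{kj}\le0\ \text{ for }j<k. \tag{3}
$$
Call $J\subseteq\{1,\ldots,N\}$ *flat* if $M_{ij}\ge-D$ for all $i<j$ in $J$. In a flat set, a later cut is never very slack at an earlier iterate. Our first theorem reduces the analysis of a whole run to that of its flat sets.

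**Theorem 1.** *If every flat set has at most $h$ elements, then $N\le(h+1)^D-1$.*

The proof starts from the fact that at most $D$ cuts suffice to exclude all earlier iterates. A form of this fact underlies the linear programming algorithm of Clarkson (1995). We show that, within any interval of iterations, the cuts that carry the largest weight in these small certificates form a flat set.

The second theorem states that flat sets are small. Put $r=D+1$ and $Q=(4rD+1)^r$.

**Theorem 2.** *Let $J$ be flat.*

*(a) If $\|a_j\|\le\alpha$ and $\|z_j\|\le\beta$ for $j\in J$, and $\alpha\beta\ge1$, then $|J|\le Q(1+r\log(\alpha\beta))$.*

*(b) If there is a real matrix $T$ such that each $a_j$, $j\in J$, equals $Tx_j$ for some $x_j\in\{-U,\ldots,U\}^m$, where $U\ge1$ is an integer, then*
$$
|J|\le2(m+r)\,Q\,\big\lceil2r\log(4(m+r)U)\big\rceil .
$$

Part (b) does not depend on the entries of $T$. It is a multidimensional relative of Goemans's lemma on geometrically decreasing subset sums (see Radzik 1998), and its proof ends with a similar count. Together the two theorems give the upper bounds of Table 1.

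**Corollary 3.** *Assume that master solutions are chosen consistently.*

*(a) Column generation solves (1) in $O_d((m\log m)^{d+1})$ iterations for all real $A,b,c$.*

*(b) If $Ax$ and $c^Tx$ have integer entries of absolute value at most $U$ for all $x\in\mathcal X$, it takes $O_d(\log^{d+1}U)$ iterations.*

*(c) If $\Pi$ has diameter $R$ and the subgradients have norm at most $G$, then Kelley's method reaches $V_k\le\epsilon GR$ within $O_d(\log^{d+1}(1/\epsilon))$ iterations.*

**Proof.** The coefficient vector $(Ax,1,-c^Tx)$ is a linear image of $(x,1)\in\{0,1\}^{m+1}$. Theorems 1 and 2(b) therefore give (a). For (b), apply Theorem 2(b) with $T$ the $r\times r$ identity.

For (c), translate and rescale so that $\pi^0=0$, $f(0)=0$ and $G=R=1$. The subgradient inequalities give $|f(\pi^j)|\le1$, so $a_j=(s_j,-1,\ell_j(0))$ has norm at most $\sqrt6$. Also $-1\le\ell_0(\pi^k)\le\theta_k\le0$, so $\|z_k\|\le\sqrt3/\epsilon$ as long as $V_k>\epsilon$. Now apply Theorems 1 and 2(a). ∎

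The implied constants are $2^{O(d^2\log(d+1))}$. Part (a) applies in particular to the hull approach for paths, trees and matchings with any fixed number of resources.

### 2.4 Relations to the classical slow examples

In Nemirovski's examples the master problem has many solutions, and an adversary chooses among them. The following small example, in the same spirit, shows that some assumption on ties is needed.

**Proposition 4.** *If ties in Step 2 are broken arbitrarily, Kelley's method can take $\Omega(\epsilon^{-1/3})$ iterations for $d=3$.*

**Proof.** For an integer $L\ge2$, let $\Pi=[0,L]\times[0,L^2]\times[-1,1]$ and
$$
f(\pi)=\max\Big\{|\pi_3|,\ \max_{s=1,\ldots,L}(2s\pi_1-s^2-\pi_2)\Big\}.
$$
Then $\min_\Pi f=0$ and $GR=O(L^3)$. The iterates $(0,L^2,1)$ and $(0,L^2,-1)$ reveal the pieces $\pm\pi_3$. At the point $(k,k^2-1,0)$, the piece indexed by $s$ equals $1-(k-s)^2$. Hence these points, for $k=1,\ldots,L$, solve successive master problems, and $f=1$ at all of them. ∎

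Ties are exceptional in (1). The dual polyhedra are pointed, so a tie requires an edge orthogonal to $(b,1)$. For given $A$, $c$ and $\mathcal X$ there are finitely many edge directions. Corollary 3(a) thus holds with no rule at all for every $b$ outside a finite union of hyperplanes.

## 3 Worst-case performance

We now show that the exponent $d+1$ cannot be lowered.

**Theorem 5.** *Fix $d\ge2$. For every integer $n\ge2$ there are:*

*(a) a polytope $\Pi\subset\mathbf R^d$, a polyhedral convex function $f$ and a starting point, such that the first $n(n+1)^d$ iterates of Kelley's method all satisfy $f(\pi^k)-\min_\Pi f\ge2^{-O_d(n)}GR$;*

*(b) an instance of (1) with $m=O_d(n)$, integer data of $O_d(n)$ bits, and $O_d(n)$ initial columns, on which column generation takes at least $n(n+1)^d$ iterations.*

*In both cases, Steps 2 and 3 have unique solutions in all these iterations.*

The construction has two parts. A system of weighted constraints in $d$ variables makes the algorithm count from $0$ to $(n+1)^d-1$ in base $n+1$. Small copies of this system are then placed at points of a parabola, and the remaining pieces of $f$ lead the algorithm from one copy to the next. The index of the copy is the additional digit. Taking $n$ proportional to $m$, $\log U$ or $\log(1/\epsilon)$ gives the last column of Table 1.

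## 4 Conclusion

Column generation with consistently chosen dual solutions makes a strongly polynomial number of iterations for every fixed number of linking constraints. Under the same condition, Kelley's method has worst-case complexity $\Theta_d(\log^{d+1}(1/\epsilon))$ for each $d\ge2$. Two questions remain. We have not determined the best dependence of the constants on $d$. Our proof also uses the fact that cuts are never discarded, so it does not cover variants that keep only the current basis, such as the simplex method with Dantzig's rule.

## 5 Appendix

When $s$ and $t$ are indices, $[s,t]$ denotes $\{s,\ldots,t\}$.

### Theorem 1:

**Proof.** *Certificates.* Fix $t\le N$ and let $C_t=\operatorname{conv}\{y_1,\ldots,y_t\}$. We claim that no point of $C_t$ satisfies all of $g_1,\ldots,g_t$.

Suppose that a convex combination $y=\sum_k\omega_ky_k$ does. Then $y\in Y_t$. By convexity, $\Phi(y)\le\sum_k\omega_k\Phi(y_k)$ in every coordinate. The sets $Y_k$ decrease, so $\Phi(y_k)\le\Phi(y_t)$ lexicographically for $k\le t$. Convex combinations preserve lexicographic inequalities, so $\Phi(y)\le\Phi(y_t)$ lexicographically. Uniqueness gives $y=y_t$, which contradicts $g_t(y_t)>0$.

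By Helly's theorem, some $D+1$ or fewer of the sets $C_t,\{g_1\le0\},\ldots,\{g_t\le0\}$ have empty intersection. All cuts are satisfied at a common point, so $C_t$ is one of these sets. Hence the maximum of at most $D$ of the cuts is positive on the compact convex set $C_t$. By the minimax theorem, some convex combination of those cuts is positive on $C_t$. Evaluating it at $y_k$ and dividing by $V_k$, we obtain a set $B_t\subseteq[1,t]$ with $|B_t|\le D$ and weights $\lambda^t_j>0$ such that
$$
\sum_{j\in B_t}\lambda_j^tM_{kj}>0\qquad\text{for all }k\le t. \tag{4}
$$

*Induction.* Define the *order* of an interval $I=[s,e]\subseteq[1,N]$ as $\max_{t\in I}|B_t\cap[s,t]|$. We prove by induction on $q$ that an interval of order at most $q$ has at most $(h+1)^q-1$ elements. Since $[1,N]$ has order at most $D$, the theorem follows.

Let $t\in I$ and $k\in[s,t]$. By (3), the terms of (4) with $j<s$ are nonpositive. Therefore
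$$
\sum_{j\in B_t\cap[s,t]}\lambda_j^tM_{kj}>0\qquad\text{for all }k\in[s,t]. \tag{5}
$$
In particular $B_t\cap[s,t]$ is nonempty, which settles the case $q=0$.

Let $j(t)$ be an element of $B_t\cap[s,t]$ with the largest weight $\lambda^t_j$. Every entry of $M$ is at most 1, so (5) gives
$$
M_{k,j(t)}>-(D-1)\qquad\text{for all }k\in[s,t]. \tag{6}
$$
The set $J=\{j(t):t\in I\}$ is flat. Indeed, if $i<j(t)$ are two of its elements, then $i\in[s,t]$ and (6) applies. Hence $|J|\le h$.

Removing $J$ from $I$ leaves at most $h+1$ intervals. Let $I'=[s',e']$ be one of them, and let $t\in I'$. The index $j(t)$ lies in $B_t\cap[s,t]$ but not in $I'$, so $|B_t\cap[s',t]|\le q-1$. Thus $I'$ has order at most $q-1$, and
$$
|I|\le h+(h+1)\big((h+1)^{q-1}-1\big)=(h+1)^q-1. \qquad∎
$$

### Theorem 2:

**Proof.** Assume that $J$ is nonempty, and renumber its elements in increasing order as $1,\ldots,h$. Choose $\eta>0$ with $\eta\|z_i\|\le1$ for all $i\le h$. In case (a), take $\eta=1/\beta$. Append vectors $a_{h+1},\ldots,a_{h+r}$ equal to $\eta$ times the unit vectors of $\mathbf R^r$. For $i\le h$ we then have
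$$
z_i^Ta_i=1,\qquad z_i^Ta_j\le0\ \ (j<i),\qquad |z_i^Ta_j|\le D\ \ (i\le j\le h+r). \tag{7}
$$
For $s\le h$, let $\Delta_s$ be the largest absolute determinant of $r$ vectors among $a_s,\ldots,a_{h+r}$. Note that $\Delta_s\ge\eta^r>0$. We first show that
$$
\Delta_s>2\Delta_{s+Q}\qquad\text{whenever }s+Q\le h. \tag{8}
$$

Suppose not, and take a basis that attains $\Delta_{s+Q}$. By Cramer's rule, the $Q+1$ vectors $a_s,\ldots,a_{s+Q}$ have coordinates in $[-2,2]$ in this basis. Divide $[-2,2]$ into $4rD+1$ equal intervals, each shorter than $1/(rD)$. This divides the coordinate cube into $Q$ cells, so two of the vectors, say $a_j$ and $a_i$ with $j<i$, share a cell. All basis vectors have index at least $s+Q\ge i$. The last part of (7) therefore gives
$$
z_i^T(a_i-a_j)<r\cdot\frac1{rD}\cdot D=1 .
$$
The first two parts of (7) give $z_i^T(a_i-a_j)\ge1$. This contradiction proves (8).

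*(a)* Here $\eta\le\alpha$, so Hadamard's inequality gives $\Delta_1\le\alpha^r$. By (8), $2^{\lfloor(h-1)/Q\rfloor}\le\Delta_1/\eta^r\le(\alpha\beta)^r$, which yields the bound.

*(b)* Put $m'=m+r$ and append the last $r$ vectors to $T$ as new columns. Then each of $a_1,\ldots,a_{h+r}$ is the image of a vector in $\{-U,\ldots,U\}^{m'}$. Set
$$
p=2m',\qquad H=2pU,\qquad \Gamma=Q\lceil2r\log H\rceil .
$$
We must show that $h\le p\Gamma$. Suppose otherwise, and let $s_i=1+(i-1)\Gamma$ for $i=1,\ldots,p+1$. By (8), $\Delta_{s_i}>H^{2r}\Delta_{s_{i+1}}$ for $i\le p$.

Let $K_i$ be the convex hull of the vectors $\pm a_j$ with $j\ge s_{i+1}$. By multilinearity, any $r$ vectors in $H^2K_i$ have absolute determinant at most $H^{2r}\Delta_{s_{i+1}}$. Hence some $a_j$ with $s_i\le j<s_{i+1}$ lies outside $H^2K_i$. Call it $w_i$.

The sums $\sum_{i=1}^p\kappa_iw_i$ with $\kappa_i\in\{0,\ldots,H\}$ are all distinct. Otherwise there is a nontrivial relation among the $w_i$ with integer coefficients of absolute value at most $H$. Its first nonzero term gives $w_i\in pHK_i\subseteq H^2K_i$, a contradiction.

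Each of these $(H+1)^p$ sums is the image of an integer vector with $m'$ entries of absolute value at most $pHU=H^2/2$. Therefore
$$
(H+1)^{2m'}\le(H^2+1)^{m'},
$$
which is false. ∎

### Theorem 5:

**Proof.** *Step 1: a counter.* Define $P_0=0$ and $P_\ell=n(P_{\ell-1}+1)^2+n$, and put
$$
P=P_d+1,\qquad \Lambda=16nP,\qquad K=2\cdot3^n\Lambda^d .
$$
For fixed $d$, the numbers $P$ and $\Lambda$ are polynomial in $n$. For $v\in\mathbf R^d$, set $v_0=0$ and $u_\ell=v_\ell-n(v_{\ell-1}+1)^2$.

On each level $\ell=1,\ldots,d$ we place one *base constraint* $v_{\ell-1}-v_\ell\le0$, with weight $K$. We also place the constraints
$$
j+n\big(2s(v_{\ell-1}+1)-s^2\big)-v_\ell\le0\qquad(s=1,\ldots,P;\ j=1,\ldots,n), \tag{9}
$$
with weights $K^\ell3^{-j}$. The left side of (9) equals $j-u_\ell-n(v_{\ell-1}+1-s)^2$. Every weight is an integer and is at least $2\Lambda^d$.

Suppose that the base constraints and some of the constraints (9) are known. Those on level $\ell$ say that $v_\ell\ge\psi_\ell(v_{\ell-1})$, where $\psi_\ell$ is strictly increasing and $2nP$-Lipschitz. Define the *state* $\bar v$ by $\bar v_\ell=\psi_\ell(\bar v_{\ell-1})$. By induction it is an integer vector with $0\le\bar v_\ell\le P_\ell$. For any $0<\kappa\le1$, we claim that
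$$
\bar v\ \text{ uniquely minimizes }\ \kappa v_d+\max\{0,\text{ weighted left sides of the known constraints}\}. \tag{10}
$$
If the largest unweighted violation at $v$ is $\tau>0$, induction gives $\bar v_\ell-v_\ell\le\Lambda^\ell\tau$. The first term in (10) then falls by at most $\Lambda^d\tau$, while the second is at least $2\Lambda^d\tau$. If there is no violation and $v\ne\bar v$, strict monotonicity gives $v_d>\bar v_d$. This proves (10).

Start with the base constraints only, and repeatedly add the constraint with the largest weighted violation at the current state. Level $\ell$ has a violated constraint exactly when $u_\ell<n$. On that level the largest weighted violation occurs only at
$$
s=\bar v_{\ell-1}+1,\qquad j=\max\{1,u_\ell+1\},
$$
because $(j-u_\ell)3^{-j}$ strictly decreases from that $j$ on. Its value lies between $K^\ell3^{-n}$ and $K^\ell P$. Since $K>3^nP$, the constraint is taken from the last violated level.

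Adding it leaves the earlier coordinates unchanged, sets $u_\ell=j$, and strictly increases $\bar v_\ell,\ldots,\bar v_d$. On each level $i>\ell$, all known constraints (9) now have $s\le\bar v_{i-1}$, so $u_i\le0$. Initially all $u_i\le0$ as well. The digits $\max\{0,u_i\}$ therefore count in base $n+1$. The process visits exactly $(n+1)^d$ states, and only the last satisfies all the constraints.

*Step 2: copies along a parabola.* For $p=0,\ldots,n+1$, let
$$
t_p=3^{-p},\qquad \sigma_p=45^{-p},\qquad o_p=(t_p,t_p^2,0,\ldots,0)\in\mathbf R^d .
$$
Put $\delta=\sigma_{n+1}/40$ and $S=3P/\delta$. We say that $\pi$ is *near* $o_p$ if $\|\pi-o_p\|_\infty\le\delta$. For $p=1,\ldots,n+1$, define
$$
\begin{aligned}
e_p(\pi)&=\pi_2-2t_p\pi_1+t_p^2,\\
F_p(\pi)&=5^{-p}\big(e_p(\pi)-2t_p^2\big),\\
v^p(\pi)&=S^2e_p(\pi)\,(\Lambda,\Lambda^2,\ldots,\Lambda^d)+S\,(\pi_1-t_p,\pi_3,\ldots,\pi_d,0).
\end{aligned}
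$$
The affine map $v^p$ is invertible, and $F_p$ equals a constant plus $\kappa v^p_d$ for some $0<\kappa\le1$. *Copy $p$* is the system of Step 1 in the coordinates $v^p$. We need three facts.

(i) *If $v^p(\pi)\in[0,P]^d$, then $\pi$ is near $o_p$.* The last coordinate gives $|e_p|\le P/S$ and shows that the first summand of $v^p$ lies in $[0,P]^d$. So $|\pi_1-t_p|,|\pi_3|,\ldots,|\pi_d|\le P/S$. Finally, $\pi_2-t_p^2=e_p+2t_p(\pi_1-t_p)$ has absolute value at most $3P/S=\delta$.

(ii) *If $\pi$ is near $o_q$ and $q\ne p$, every constraint of copy $p$ has left side at most $-1$.* We have $e_p(\pi)\ge(t_q-t_p)^2-3\delta\ge9^{-n-1}$, so $\xi=S^2e_p(\pi)\ge4S$. The second summand of $v^p$ has entries of absolute value at most $2S$. Hence $\xi\Lambda^\ell/2\le v_\ell\le2\xi\Lambda^\ell$ for $\ell\ge1$. Each left side on level $\ell$ is at most
$$
n+2nP(v_{\ell-1}+1)-v_\ell\le\xi\Lambda^{\ell-1}(7nP-8nP)\le-1 .
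$$

(iii) *Near $o_q$, all $|F_p|\le1/4$. If $q\ge1$, then $F_q$ is negative there and exceeds $F_1,\ldots,F_{q-1}$. If $q\le n$, then $F_{q+1}$ exceeds $\sigma_{n+1}$ and all other $F_p$ there.* Indeed, $F_p(o_q)=5^{-p}((t_q-t_p)^2-2t_p^2)$ has absolute value at most $1/5$, and
$$
F_p(o_q)\ \begin{cases}<-\sigma_p,&p<q,\\ =-2\sigma_q,&p=q,\\ =2\sigma_{q+1},&p=q+1,\\ <1.8\,\sigma_{q+1},&p\ge q+2.\end{cases}
$$
Moving to a point near $o_q$ changes each value by at most $3\delta<\sigma_{n+1}/10$.

*Step 3: proof of (a).* Let $\Pi$ consist of the points of $[-2,2]^d$ that satisfy the base constraints of all copies. Let $f$ be the maximum of the pieces $F_p$ and the *penalty pieces* $F_p+W\gamma(v^p)$. Here $p=1,\ldots,n+1$, the function $\gamma$ runs over the left sides of the constraints of Step 1, and $W$ is the weight of $\gamma$. All coefficients are $2^{O_d(n)}$ in absolute value, so $GR\le2^{O_d(n)}$. By (ii) and (iii), the penalty pieces of copy $p$ are below $-1$ near $o_q$ whenever $q\ne p$.

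Start at $\pi^0=o_0$, which lies in $\Pi$ by (ii) and reveals $F_1$ by (iii). Say that the method is in *stage $p$* if the revealed pieces are $F_1,\ldots,F_p$ and some penalty pieces of copies $1,\ldots,p$. Let $\bar\pi$ be the point whose coordinates $v^p$ are the current state of copy $p$. By (i) it is near $o_p$, and by (ii) it lies in $\Pi$.

By (iii), the maximum of the revealed pieces at $\bar\pi$ is $F_p(\bar\pi)$. At every other point of $\Pi$, statement (10) shows that $F_p$ and the revealed penalty pieces of copy $p$ already have a larger maximum. So $\bar\pi$ is the unique next iterate.

If the state violates a constraint, the unique largest piece at $\bar\pi$ is the one selected in Step 1, since its value is at least $2\Lambda^d-1/4$. If the state is the last one and $p\le n$, the unique largest piece is $F_{p+1}$, and stage $p+1$ begins. Each of the first $n$ stages thus has $(n+1)^d$ iterations.

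By (iii), $f>\sigma_{n+1}$ at $\pi^0$ and at all these iterates. At the last state of copy $n+1$, all pieces are negative, so $\min_\Pi f<0$. This proves (a).

*Step 4: proof of (b).* Replace $\Pi$ by $\mathbf R^d$. Reveal initially $F_1$ and the $d(n+1)$ penalty pieces that come from base constraints. The run is unchanged. Statement (10) holds on all of $\mathbf R^d$, and in stage $p$ the additional pieces from other copies are below $-1$ at $\bar\pi$.

Translate by $(2,\ldots,2)$, so that all iterates are nonnegative, and multiply $f$ by $45^{n+1}$. Every piece then has integer coefficients of $O_d(n)$ bits. Write each of its $d+1$ coefficients as a difference of two binary numbers, and let $x\in\{0,1\}^m$ list their digits, where $m=O_d(n)$. For fixed $A$ and $c$, whose entries are zeros and signed powers of two, the piece equals $\pi^TAx-c^Tx$.

Let $\mathcal X$ be the set of these vectors, let $\mathcal X_0$ encode the initially revealed pieces, and let $b=0$. The dual restricted master problem minimizes the maximum of the revealed pieces over $\pi\ge0$. It has a finite optimum, so the primal is feasible. Pricing returns the largest piece. Column generation therefore reproduces the run above. ∎
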